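# Superfluidity of the Planar Bose Gas at Positive Temperature, with or without Disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional grand canonical Bose gas with a weak repulsive interaction is superfluid in the thermodynamic limit, although it has no condensate. Twisting the boundary condition by an angle $\theta$ costs a free energy of order $\rho\theta^2$, uniformly in the volume and down to zero temperature. The result holds in a bounded random potential of any strength, for every chemical potential above the bottom of the one-particle spectrum. The proof cuts the Feynman–Kac loops into bridges and resamples their midpoints. This produces planar networks of independent currents, which we analyse by a multiscale coupling.

## 1 Introduction and Results

Following Fisher, Barber and Jasnow [FBJ73], one measures superfluidity by putting a gas on a torus of side $L$ and multiplying the wave function by $e^{\mathrm i\theta}$ whenever a particle goes around it. A normal fluid ignores this twist when $L$ is large. A planar superfluid pays a free energy $\Omega(\theta)-\Omega(0)\approx\rho_s\theta^2/2$, where $\rho_s$ is its superfluid density. In the Feynman–Kac representation [Gin70] the gas is a random family of Brownian loops, and Pollock and Ceperley [PC87] observed that
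$$e^{-\beta(\Omega(\theta)-\Omega(0))}=\mathbb E\big[e^{\mathrm i\theta W}\big],\tag{1.1}$$
where $W$ is the total winding number of the loops in the direction of the twist.

In the plane there is no Bose–Einstein condensation at positive temperature [Hoh67]. The theory of Berezinskii, Kosterlitz, Thouless and Nelson [Ber72, KT73, NK77] nevertheless predicts $\rho_s>0$ at low temperature, as observed in helium films [BR78]. Superfluidity is also expected to survive on a disordered substrate [FWGF89], even though the low-lying one-particle states are then localized (see for instance [BK05]).

To our knowledge, neither prediction has been proved for an interacting continuum gas. Lieb, Seiringer and Yngvason [LSY02] proved superfluidity of the three-dimensional ground state in the Gross–Pitaevskii limit, and [KMSY15] treats a one-dimensional random potential in Gross–Pitaevskii theory. Condensation in the thermodynamic limit was recently obtained for dilute hard spheres [OAI26], by a mechanism that needs three dimensions. Kosterlitz–Thouless phases are known for classical lattice models [FS81], also with disorder [DG25, DEG26]. Our main theorem can be summarized as follows.

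> The weakly interacting planar Bose gas has a positive superfluid fraction in the thermodynamic limit at positive temperature. This remains true in a bounded random potential, as soon as the chemical potential exceeds the bottom of the spectrum.

Bellot, Dereudre and Maïda [BDM24] treat the gas as a point process of single bridges rather than loops, with the permutation and the Brownian shapes stored as marks. Time-shift invariance then turns superstability into entropy bounds at any activity, and the bridges can be resampled locally. Our density bounds borrow this use of time-shift invariance. We also work with bridges, because at positive chemical potential the free loop measure diverges. We freeze the permutation and resample only the Brownian shapes. The estimates must be sharp in the coupling constant, so we prove them from scratch.

Several other ideas are borrowed. The plan of bounding bad cells jointly and then exchanging midpoints between trajectories comes from [OAI26], where the exchange follows transient paths as in Peres and Sly [PS14]. We decouple bridges with Edwards–Sokal bonds [ES88]. The resulting network problem is a relative of the reconstruction problem of Garban and Sepúlveda [GS20], who treat Gaussian fields by the method of [FS81]. Our currents are not Gaussian and our networks have dependent defects. The main technical contribution is a direct coupling that handles both. It removes defects scale by scale, in the manner of Gács's islands of errors [DRS12].

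The rest of this section states the results. Section 2 introduces two auxiliary models and the link between them. Section 3 contains the proofs, and Appendix A lists the notation.

### 1.1 Interaction and Assumptions

**Hypothesis I.** The pair potential $v:\mathbb R^2\to[0,\infty)$ is measurable, even and bounded. It vanishes outside a disc of radius $R$ and is bounded below by a positive constant near the origin.

**Hypothesis II.** The external potential $V\geq0$ is a jointly measurable random function on $\mathbb R^2$, bounded by a deterministic constant. Its law is invariant under $\mathbb Z^2$, and its restrictions to two sets at distance greater than $R$ are independent.

We write $E_0$ for the almost sure bottom of the spectrum of $-\frac12\Delta+V$ on $\mathbb R^2$. The case $V=0$ is allowed. We have $E_0=0$ in that case, and also for alloy-type potentials whose independent non-negative couplings have $0$ in their support.

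### 1.2 Twisted Boundary Conditions

**Definition 1.2.1.** For an integer $L>2R$, let $\mathbb T_L=\mathbb R^2/L\mathbb Z^2$ carry the restriction of $V$ to $[0,L)^2$. On the bosonic Fock space over $L^2(\mathbb T_L)$, let $H_\theta$ act on $N$ particles as
$$\sum_{i=1}^N\Big(\tfrac12\big(-\mathrm i\nabla_i+\theta e_1/L\big)^2+V(x_i)-\mu\Big)+\lambda\sum_{i<i'}v(x_i-x_{i'}).$$
We set $H=H_0$ and $\Omega(\theta)=-\beta^{-1}\log\operatorname{Tr}e^{-\beta H_\theta}$. The density is $\rho=\langle N\rangle/L^2$, computed in the Gibbs state of $H$. The superfluid density is $\rho_s=\Omega''(0)$.

### 1.3 Superfluidity

**Theorem 1.3.1 (proof in Section 3.6).** *Assume Hypotheses I and II, and let $\mu>E_0$ and $\beta_0>0$. There are deterministic constants $\lambda_0,c>0$ and an almost surely finite $L_0$ such that, for all $0<\lambda\le\lambda_0$, $\beta\geq\beta_0$, $L\geq L_0$ and $|\theta|\le\pi$,*
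$$c\,\frac{\rho\,\theta^2}2\;\le\;\Omega(\theta)-\Omega(0)\;\le\;\frac{\rho\,\theta^2}2,\qquad c\le\lambda\rho\le\frac1c .$$

Letting $\theta\to0$ or $\beta\to\infty$ gives the following.

**Corollary 1.3.2.** *Under the same conditions, $c\le\rho_s/\rho\le1$ and $\mathbb E[W^2]\geq c\beta\rho$. The ground state energy of $H_\theta$ exceeds that of $H$ by at least $c^2\theta^2/(2\lambda)$.*

The next proposition shows that this superfluid has no condensate. It also shows that the condition on $\mu$ is sharp when $E_0=0$.

**Proposition 1.3.3 (proof in Section 3.6).**

1. *In the setting of Theorem 1.3.1, with $\lambda$ and $\beta$ fixed, the largest eigenvalue of the one-particle density matrix is $o(L^2)$.*
2. *If $\mu<0$, then for all $\lambda,\beta>0$ the quantity $\sup_\theta|\Omega(\theta)-\Omega(0)|$ tends to zero exponentially in $L$.*

**Remark 1.3.4.** The coupling $\lambda$ is small but stays fixed as $L\to\infty$. We do not treat hard cores, optimize $c$, or address the jump of $\rho_s$ predicted in [NK77].

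## 2 Auxiliary Models

We fix $\mu>E_0$ and $\beta_0$, and take $\lambda\le1$ and $L$ large. The positive constants $c,C$ depend only on $v$, the law of $V$, $\mu$ and $\beta_0$. The symbols $\mathbb P$ and $\mathbb E$ refer to a fixed realization of $V$, and $|x-y|$ is the distance on the relevant torus.

### 2.1 Layers of Bridges

Let $n=2\lceil\beta/\beta_0\rceil$ and $\tau=\beta/n$. Thus $n$ is even and $\beta_0/4\le\tau\le\beta_0/2$.

A *bridge* is a continuous path $\omega:[0,\tau]\to\mathbb T_L$. Its increments are computed on a lift to $\mathbb R^2$, and $\operatorname{osc}\omega$ is their largest norm. We write $\mathbb W_{x,y}$ for the unnormalized Wiener measure on bridges from $x$ to $y$, and
$$\bar f(\omega)=\frac1\tau\int_0^\tau f(\omega(s))\,ds,\qquad U(\omega,\omega')=\lambda\int_0^\tau v(\omega(s)-\omega'(s))\,ds .$$

**Definition 2.1.1.** A *tilt* is a bounded measurable function $F\le1$ on bridges which is invariant under time reversal. Let $T_F$ be the operator on Fock space that acts on symmetric functions of $N$ variables with the kernel
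$$\int\prod_i\mathbb W_{x_i,y_i}(d\omega_i)\,\exp\Big(\sum_i\big(\tau\mu-\tau\bar V(\omega_i)+F(\omega_i)\big)-\sum_{i<i'}U(\omega_i,\omega_{i'})\Big).$$
We set $Z[F]=\operatorname{Tr}T_F^{\,n}$ and $\Psi(F)=\frac1n\log(Z[F]/Z[0])$.

The operator $T_F$ is self-adjoint. By the Feynman–Kac formula, $T_{\bar f}=\exp(-\tau H+d\Gamma(f))$, where $d\Gamma(f)=\sum_if(x_i)$. Hypothesis I implies superstability: $N$ points have pair energy at least $\lambda(cN^2/L^2-CN)$. Hence $e^{tN}T_F$ is Hilbert–Schmidt for every $t$, and the traces below converge absolutely.

The number $Z[F]$ is the mass of a measure on sequences $(\gamma_k)_{k\in\mathbb Z/n\mathbb Z}$ of finite sets of bridges, called *layers*. The end points of $\gamma_k$ are the starting points of $\gamma_{k+1}$. We denote the normalized measure by $\mathbb P_F$ and set $\mathbb P=\mathbb P_0$. Formula (1.1) holds with
$$W=\frac1L\sum_k\sum_{\omega\in\gamma_k}(\omega(\tau)-\omega(0))\cdot e_1 .$$
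Since $n$ is even, Hölder's inequality for Schatten norms gives, for any tilts $F_k$,
$$\mathbb E\exp\Big(\sum_k\sum_{\omega\in\gamma_k}F_k(\omega)\Big)=\frac{\operatorname{Tr}(T_{F_1}\cdots T_{F_n})}{Z[0]}\le\exp\Big(\sum_k\Psi(F_k)\Big).\tag{2.1}$$

### 2.2 Networks

Consider the graph $(\mathbb Z/K\mathbb Z)^2$. The oriented edges $(z,z+e_1)$ and $(z,z+e_2)$ are said to be *issued from* $z$. Faces are identified with their centres. For a function $J$ on edges, $\operatorname{div}J(z)$ is the outflow minus the inflow at $z$, and
$$\Phi(J)=\frac1K\sum_{e\parallel e_1}J_e .$$

**Definition 2.2.1.** A *network* with parameter $M$ is this graph with each edge declared open or closed. It carries independent currents $J_e$, which are $\mathrm{Binomial}(M,\frac12)$ on open edges and $0$ on closed edges. Its *predictability* is
$$\kappa=\mathbb E\Big[\big|\mathbb E[e^{\mathrm i\theta\Phi(J)}\mid\operatorname{div}J]\big|^2\Big],$$
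regarded as a function of the set of closed edges.

The external potential will close some edges permanently, so we need a notion of sparseness. Set
$$p=64^{-19},\qquad b_j=64^{j+3},\qquad a_0=2,\qquad a_{j+1}=b_ja_j,$$
and define $j_*$ by $a_{j_*}\le K<a_{j_*+1}$.

**Definition 2.2.2.** Let $\mathcal O$ be a set of vertices. For a face $y$, let $w_0(y)=1$ if a side of $y$ is issued from $\mathcal O$, and $w_0(y)=p$ otherwise. Let
$$w_{j+1}(y)=w_j(y)\Big(\tfrac12b_j^{-4}+\sum_{y':\,a_j<|y'-y|\le a_{j+1}/3}w_j(y')\Big).\tag{2.2}$$
We call $\mathcal O$ *sparse* if $\sum_yw_{j_*}(y)\le\frac12$.

**Lemma 2.2.3.** *If the vertices belong to $\mathcal O$ independently, each with probability at most $p/3$, then $\mathcal O$ fails to be sparse with probability at most $CK^{-3/2}$.*

*Proof.* By induction, $w_j(y)$ depends only on the vertices within distance $a_j/2$ of $y$. So $w_j(y)$ and $w_j(y')$ are independent in (2.2).

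We claim that $w_j(y)$ has mean at most $p_j=32p\,a_j^{-4}$. This is clear for $j=0$. Since $b_j^6a_j^{-2}\le64^{18}$, we have $a_{j+1}^2p_j\le\frac12b_j^{-4}$. The sum in (2.2) has at most $a_{j+1}^2$ terms, so $w_{j+1}(y)$ has mean at most $b_j^{-4}p_j=p_{j+1}$.

Finally $K^2p_{j_*}\le32p\,b_{j_*}^4K^{-2}$ and $\log b_{j_*}=O(\sqrt{\log K})$. Markov's inequality concludes. ∎

**Proposition 2.2.4 (proof in Section 3.5).** *There are absolute constants $M$ and $p_*>0$ with the following property. Let $\mathcal O$ be sparse. Consider $q$ networks with parameter $M$ whose closed edges are random, and whose currents are independent given these edges. Assume that*
$$\mathbb P(\text{all edges of }E\text{ are closed})\le p_*^{|E|}\tag{2.3}$$
*for every set $E$ of edges of their disjoint union, none of which is issued from $\mathcal O$. Then*
$$\mathbb E[\kappa_1\cdots\kappa_q]\le\big(1-\tfrac14\sin^2(\theta/2)\big)^q .$$

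### 2.3 From Bridges to Networks

Since $\mu>E_0$ and $C_c^\infty(\mathbb R^2)$ is separable for the $H^1$ norm, there are $\delta>0$ and a real $g\in C_c^\infty(\mathbb R^2)$ with $\|g\|_2=1$ such that, with positive probability,
$$\int\tfrac12|\nabla g|^2+Vg^2\le\mu-2\delta.\tag{2.4}$$
Let $K=\lfloor L/\ell_0\rfloor$ and $\ell=L/K\in[\ell_0,2\ell_0]$. We divide $\mathbb T_L$ into *cells* $Q_z=\ell z+[0,\ell)^2$.

**Definition 2.3.1.** The vertex $z$ is a *hole* unless (2.4) holds for some integer translate of $g$ whose support is at distance greater than $R$ from the complement of $Q_z$.

By Hypothesis II the holes are independent. We fix $\ell_0\geq1$ so large that each vertex is a hole with probability at most $p/3$.

**Proposition 2.3.2 (proof in Section 3.3).** *For small $\lambda$ there are an integer $m\geq c/\lambda$ and $q=nm$ random networks with parameter $M$ which satisfy (2.3), with $\mathcal O$ the set of holes, and*
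$$\big|\mathbb E\,e^{\mathrm i\theta W}\big|^2\le\mathbb E[\kappa_1\cdots\kappa_q].$$

## 3 Proofs

### 3.1 Density Bounds

We write $U(\omega\mid\gamma)=\sum_{\omega'\in\gamma\setminus\{\omega\}}U(\omega,\omega')$. The first lemma bounds the cost of removing one bridge from its loop.

**Lemma 3.1.1.** *Let $F$ be a tilt, and let $\phi>0$ be a function on $\mathbb T_L$ whose logarithm is $1$-Lipschitz. Put $\phi^*(\omega)=\max_s\phi(\omega(s))$. For all $r\geq0$,*
$$\mathbb E_F\sum_{\omega\in\gamma_0}\phi^*(\omega)\,\mathbf 1_{\operatorname{osc}\omega\geq r}\,e^{U(\omega\mid\gamma_0)}\le Ce^{-cr^2}\Big(\int\phi+\mathbb E_F\sum_{\omega\in\gamma_0}\phi(\omega(0))\Big).$$

*Proof.* Write $T=T_F$. The factor $e^{U(\omega\mid\gamma_0)}$ cancels the interaction of $\omega$ with the other bridges. In terms of creation and annihilation operators, the left side is therefore
$$\frac1{Z[F]}\iint k(x,y)\operatorname{Tr}\big(a_x^*Ta_yT^{n-1}\big)\,dx\,dy,\qquad k(x,y)=\int\phi^*\mathbf 1_{\operatorname{osc}\geq r}\,e^{\tau\mu-\tau\bar V+F}\,d\mathbb W_{x,y}.$$
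This expression increases with $k$, because all kernels are non-negative.

Gaussian tails give $\int e^{c\operatorname{osc}^2}d\mathbb W_{x,y}\le C$. Moreover $\phi^*(\omega)\le e^{\operatorname{osc}\omega}\phi(x)$ and $|x-y|\le\operatorname{osc}\omega$. With $h_z=e^{-2|\cdot-z|}$ we obtain
$$k(x,y)\le Ce^{-cr^2}\phi(x)e^{-2|x-y|}\le Ce^{-cr^2}\int\phi(z)h_z(x)h_z(y)\,dz .$$
For the last inequality, restrict the integral to $|z-x|\le1$.

Let $a=a(h_z)$, and use an eigenbasis of $T$ with eigenvalues $t_\alpha$. Since $n$ is even, Young's inequality gives
$$\operatorname{Tr}(a^*TaT^{n-1})=\sum_{\alpha,\alpha'}|a_{\alpha'\alpha}|^2\,t_{\alpha'}t_\alpha^{n-1}\le\tfrac1n\operatorname{Tr}(aa^*T^n)+\tfrac{n-1}n\operatorname{Tr}(a^*aT^n).$$
We have $aa^*=a^*a+\|h_z\|_2^2$ and $a^*a\le\|h_z\|_1\,d\Gamma(h_z)$. Hence
$$\frac{\operatorname{Tr}(a^*TaT^{n-1})}{Z[F]}\le C+C\,\mathbb E_F\sum_{\omega\in\gamma_0}h_z(\omega(0)).$$
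Integrate against $\phi(z)\,dz$ and use $\int\phi(z)h_z(x)\,dz\le C\phi(x)$. ∎

For a bounded function $f\le1$, let $\langle\cdot\rangle_f$ be the Gibbs state of $H_f=H-d\Gamma(f)/\tau$, and let $\rho_f$ be its density. Let $N_B$ be the number of particles in a set $B$, and put $\delta'=\beta_0\delta/4$.

**Lemma 3.1.2.**

1. *For every $z$, $\langle N_{Q_z}^2\rangle_f\le C/\lambda^2$.*
2. *If $f\geq-\delta'$ and $z$ is not a hole, then $\langle N_{Q_z}\rangle_f\geq c/\lambda$.*

*Proof.* 1. Let $B_x$ be a disc centred at $x$, with a fixed radius so small that $v\geq c$ on $B_x-B_x$. Put $\nu=\sup_x\langle N_{B_x}\rangle_f<\infty$. Apply Lemma 3.1.1 with $F=\bar f$, $r=0$ and $\phi=e^{-|\cdot-x|}$. Its right side is at most $C(1+\nu)$.

On the left side, use $e^U\geq U$ and keep only the interactions that take place inside $B_x$. By time-shift invariance, the positions at every time $s$ have the law given by $\langle\cdot\rangle_f$. Therefore
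$$c\lambda\,\langle N_{B_x}(N_{B_x}-1)\rangle_f\le C(1+\nu).$$
Jensen's inequality gives $c\lambda(\nu^2-\nu)\le C(1+\nu)$, so $\nu\le C/\lambda$. The display then yields $\langle N_{B_x}^2\rangle_f\le C/\lambda^2$. A cell is covered by boundedly many such discs.

2. Let $g$ now be the translate given by Definition 2.3.1, and let $a=a(g)$. In an eigenbasis of $H_f$ with eigenvalues $\varepsilon_\alpha$, the number $\langle[a,[H_f,a^*]]\rangle_f$ is a positive multiple of
$$\sum_{\alpha,\alpha'}|a_{\alpha\alpha'}|^2(\varepsilon_{\alpha'}-\varepsilon_\alpha)\big(e^{-\beta\varepsilon_\alpha}-e^{-\beta\varepsilon_{\alpha'}}\big)\geq0 .$$
The commutation relations show that the double commutator equals
$$\int\Big(\tfrac12|\nabla g|^2+\big(V-\mu-\tfrac f\tau\big)g^2\Big)+\lambda\iint v(x-y)\big(g(x)^2a_y^*a_y+g(x)g(y)a_x^*a_y\big)\,dx\,dy .$$
The first term is at most $-\delta$. Since $|\langle a_x^*a_y\rangle_f|^2\le\rho_f(x)\rho_f(y)$, the second has expectation at most
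$$2\lambda\int(v*g^2)\rho_f\le2\lambda\|v\|_\infty\langle N_{Q_z}\rangle_f .$$
The claim follows. ∎

For a union $A$ of cells, let $\#A$ be the number of these cells. Differentiating the trace gives $\Psi(\bar f)=\int_0^1dt\int f\rho_{tf}$. So Lemma 3.1.2 implies, for some constant $c_1>0$,
$$\Psi(\bar f)\le\frac C\lambda\sum_z\sup_{Q_z}f\qquad\text{if }0\le f\le1,\tag{3.1}$$
$$\Psi(-\delta'\,\overline{\mathbf 1_A})\le-\frac{4\delta'c_1}\lambda\,\#A\qquad\text{if }A\text{ is a union of cells that are not holes.}\tag{3.2}$$

### 3.2 Entropic Bounds

We next show that bridges with a large oscillation carry only a small part of the density.

**Lemma 3.2.1.** *For every $\varepsilon>0$ there is $r$, independent of $\lambda$, $\beta$, $L$ and of the realization of $V$, such that for every union $A$ of cells the tilt $F=\overline{\mathbf 1_A}\,\mathbf 1_{\operatorname{osc}>r}$ satisfies $\Psi(F)\le\varepsilon\,\#A/\lambda$.*

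*Proof.* Let $\phi=e^{-\operatorname{dist}(\cdot,A)}$. Then $\int\phi$ and $\sum_z\sup_{Q_z}\phi$ are at most $C\#A$. Define the finite quantities
$$X=\mathbb E_F\sum_{\omega\in\gamma_0}F(\omega),\qquad Y=\mathbb E_F\sum_{\omega\in\gamma_0}\phi(\omega(0)),\qquad Y'=\mathbb E_F\sum_{\omega\in\gamma_0}\bar\phi(\omega).$$
By convexity, $0\le\Psi(F)\le X$. Lemma 3.1.1 gives
$$X\le Ce^{-cr^2}(\#A+Y).$$

A bridge with $\operatorname{osc}\omega<r_1$ satisfies $\phi(\omega(0))\le e^{r_1}\bar\phi(\omega)$. For a large constant $r_1$, Lemma 3.1.1 bounds the contribution of the other bridges to $Y$ by $\frac12(\#A+Y)$. Hence $Y\le\#A+2e^{r_1}Y'$.

The relative entropy of $\mathbb P_F$ with respect to $\mathbb P$ equals $n(X-\Psi(F))\le nX$. The entropy inequality and (3.1) give
$$Y'\le X+\Psi(\bar\phi)\le X+C\#A/\lambda .$$
Altogether $X\le Ce^{-cr^2}(X+\#A/\lambda)$, and it suffices to take $r$ large. ∎

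Fix $r$ for $\varepsilon=c_1/2$, and put $r'=r+5\ell_0+1$. Let $Q_z^+$ be the union of the cells within distance $4r'+R$ of $Q_z$.

A *site* is a pair $(k,z)$, where $k$ is a layer and $z$ is not a hole. We call it *regular* if both of the following hold, with $C_1$ a large constant:

- at least $c_1/\lambda$ bridges of $\gamma_k$ have oscillation at most $r$ and start within distance $r$ of $Q_z$;
- $\sum_{\omega\in\gamma_k}\overline{\mathbf 1_{Q_z^+}}(\omega)\le C_1/\lambda$.

**Lemma 3.2.2.** *For every set $S$ of sites, $\mathbb P(\text{no site of }S\text{ is regular})\le3^{|S|}e^{-c|S|/\lambda}$.*

*Proof.* A site that is not regular satisfies one of the three inequalities
$$\sum_{\omega\in\gamma_k}\overline{\mathbf 1_{Q_z}}(\omega)<\frac{2c_1}\lambda,\qquad\sum_{\omega\in\gamma_k}\overline{\mathbf 1_{Q_z}}(\omega)\mathbf 1_{\operatorname{osc}\omega>r}>\frac{c_1}\lambda,\qquad\sum_{\omega\in\gamma_k}\overline{\mathbf 1_{Q_z^+}}(\omega)>\frac{C_1}\lambda .$$
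It is enough to show that each inequality holds on all of a given set $S'$ with probability at most $e^{-c|S'|/\lambda}$. We use the exponential Markov inequality and (2.1).

For the first inequality, (3.2) gives the bound $e^{-2\delta'c_1|S'|/\lambda}$. For the second, Lemma 3.2.1 gives $e^{-c_1|S'|/(2\lambda)}$. For the third, apply (3.1) in layer $k$ to
$$f=\frac1{\#Q_0^+}\sum_{z:(k,z)\in S'}\mathbf 1_{Q_z^+}\le1 .$$
This gives $\exp\big((C-C_1/\#Q_0^+)|S'|/\lambda\big)$, which suffices when $C_1$ is large. ∎

### 3.3 Resampling the Midpoints

*Proof (Proposition 2.3.2).*

**Step 1: free bridges.** Call $\omega$ *confined* if $|\omega(\tau)-\omega(0)|\le r$ and $\sup_s|\omega(s)-\omega(0)|\le r'$, both measured on a lift. For a confined $\omega$ and another bridge $\omega'$ of the same layer, put
$$\hat U(\omega,\omega')=\lambda\|v\|_\infty\times\begin{cases}\tau\,\mathbf 1_{|\omega(0)-\omega'(0)|\le2r'+R}&\text{if }\omega'\text{ is confined},\\[2pt] \int_0^\tau\mathbf 1_{|\omega(0)-\omega'(s)|\le r'+R}\,ds&\text{otherwise.}\end{cases}$$
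Then $U\le\hat U\le\lambda\tau\|v\|_\infty$. Given all the bridges, we *link* each such unordered pair independently with probability $1-e^{U-\hat U}$. A bridge is *free* if it is confined and has no link.

Let $\mathcal F_1$ be the $\sigma$-algebra that records the pair of end points of every bridge, which bridges are confined, the links, and the paths of the bridges that are not free.

In the joint law, an unlinked pair has weight $e^{-U}e^{U-\hat U}=e^{-\hat U}$. This weight depends on a confined bridge only through its starting point. Hence, given $\mathcal F_1$, the free bridges are independent. A free bridge from $x$ to $y$ has a law proportional to $\mathbf 1_{\text{confined}}\,e^{-\tau\bar V}\mathbb W_{x,y}$.

**Step 2: assigning bridges to edges.** The heat kernel of the disc $B(x,r')$, killed at its boundary, is positive in the interior. So the midpoint $\omega(\tau/2)$ of a free bridge starting at $x$ has conditional density at least $c$ on $B(x,r'-1)$.

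For an edge $e=(z,z')$, put $Q_e=Q_z\cup Q_{z'}$. Say that $e$ is *within reach* if $x$ is within distance $r$ of $Q_z$. There are boundedly many such edges, and they satisfy $Q_e\subset B(x,r'-1)$. The midpoint law therefore dominates a fixed multiple of the sum of the uniform laws on these sets $Q_e$.

Using extra randomness, we can thus *assign* some free bridges to edges. Given $\mathcal F_1$, this happens independently for different bridges, and:

- each edge within reach is chosen with a fixed positive probability;
- given that $e$ is chosen, the midpoint is uniform on $Q_e$.

Let $\mathcal F_2$ be generated by $\mathcal F_1$, the assignments, and the paths of the unassigned bridges. Given $\mathcal F_2$, the midpoints of the assigned bridges are independent and uniform on their sets $Q_e$.

**Step 3: good sites.** Call $(k,z)$ *rich* if at least $c_2/\lambda$ free bridges of $\gamma_k$ start within distance $r$ of $Q_z$. Call it *good* if each of the two edges issued from $z$ receives at least $c_3/\lambda$ bridges of $\gamma_k$. We claim that, for suitable $c_2,c_3,c_4$, small $\lambda$ and every set $S$ of sites,
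$$\mathbb P(\text{no site of }S\text{ is good})\le e^{-c_4|S|/\lambda}.\tag{3.3}$$

Condition on the bridges and consider a regular site. Among the bridges counted in the first condition of regularity, select a set $\mathcal I$ of $s=\lceil\eta/\lambda\rceil$ bridges, where $\lambda\le\eta\le c_1$. They are confined, and each $\omega\in\mathcal I$ satisfies
$$\sum_{\omega'}\hat U(\omega,\omega')\le\lambda\tau\|v\|_\infty\sum_{\omega'\in\gamma_k}\overline{\mathbf 1_{Q_z^+}}(\omega')\le C_2:=\beta_0\|v\|_\infty C_1 .$$
So the bridges of $\mathcal I$ independently have no link outside $\mathcal I$, each with probability at least $e^{-C_2}$. The expected number of links inside $\mathcal I$ is at most $\eta\tau\|v\|_\infty s$. We choose $\eta$ so that this is at most $e^{-C_2}s/16$.

By Chernoff's bounds, outside an event of probability $e^{-c/\lambda}$, at least $e^{-C_2}s/2$ bridges of $\mathcal I$ have no outside link and there are at most $e^{-C_2}s/8$ inside links. The site is then rich, with $c_2=e^{-C_2}\eta/4$. Likewise, given $\mathcal F_1$, a rich site is good except with probability $e^{-c/\lambda}$, if $c_3$ is small.

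In both statements the exceptional events are conditionally independent for sites that pairwise lie in different layers or have cells more than $4r'+R$ apart. Every set of sites contains a fixed proportion of sites separated in this way.

If no site of $S$ is good, then at least a third of its sites are of one of three types: not regular, regular but not rich, or rich but not good. A union bound and Lemma 3.2.2 give $C^{|S|}e^{-c|S|/\lambda}$. This proves (3.3).

**Step 4: the networks.** Let $m=\lfloor c_5/\lambda\rfloor$, where $c_5\le c_3/M$ and $e^{-c_4/(2c_5)}\le p_*$. For each good site $(k,z)$ and each edge issued from $z$, form $m$ disjoint *packets* of $M$ bridges assigned to that edge, by an $\mathcal F_2$-measurable rule.

The network $(k,i)$, for $1\le i\le m$, uses the $i$-th packets of layer $k$. Its edge $e=(z,z')$ is open exactly when $(k,z)$ is a good site. In that case $J_e$ is the number of bridges of the packet whose midpoint lies in $Q_{z'}$.

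Given $\mathcal F_2$, these currents are independent and $\mathrm{Binomial}(M,\frac12)$. Each site controls $2m$ edges, so (3.3) implies (2.3).

**Step 5: the winding number.** Let $\mathcal X$ record the $2n$ unlabelled point sets $\{\omega(0):\omega\in\gamma_k\}$ and $\{\omega(\tau/2):\omega\in\gamma_k\}$. The Feynman–Kac weight factorizes over the $2n$ half-layers, so these are independent given $\mathcal X$. In particular
$$W'=\frac1L\sum_k\sum_{\omega\in\gamma_k}(\omega(\tau/2)-\omega(0))\cdot e_1$$
and $W-W'$ are independent given $\mathcal X$.

Let $\mathcal G$ be generated by $\mathcal F_2$, the midpoints of the bridges that are in no packet, and the unlabelled set of midpoints of each network. Then $\mathcal X\subset\mathcal G$, and
$$\big|\mathbb E\,e^{\mathrm i\theta W}\big|^2\le\mathbb E\big|\mathbb E[e^{\mathrm i\theta W'}\mid\mathcal X]\big|^2\le\mathbb E\big|\mathbb E[e^{\mathrm i\theta W'}\mid\mathcal G]\big|^2 .\tag{3.4}$$

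The midpoint of a bridge in a packet of $e=(z,z')$ is $\ell z$ or $\ell z'$ plus an offset in $[0,\ell)^2$. The sum of all offsets is $\mathcal G$-measurable. Therefore $W'$ is the sum of the fluxes $\Phi(J)$ of the networks plus a $\mathcal G$-measurable term.

Now condition on $\mathcal F_2$, so that the networks are independent. In one network, knowing the number of midpoints in every cell is equivalent to knowing $\operatorname{div}J$. Given $J$, the midpoints form independent uniform samples of these sizes in the cells. So the unlabelled set carries no information on $J$ beyond $\operatorname{div}J$. The right side of (3.4) thus equals $\mathbb E[\kappa_1\cdots\kappa_q]$. ∎

### 3.4 Dials

Let $\mathsf f(t)=A^{-1}\cos^2(\pi t/2A)$ on $[-A,A]$, and $\mathsf f=0$ elsewhere. This probability density has Fisher information $I=\int(\mathsf f')^2/\mathsf f=\pi^2/A^2$.

**Lemma 3.4.1.** *Let $X$ be a finite vector of independent variables with density $\mathsf f$, and let $\xi\neq0$ be a deterministic vector.*

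1. *The laws of $X$ and $X+\xi$ are within $\sqrt I|\xi|$ in total variation.*
2. *Using independent extra randomness, one can define an event $\mathcal A$ with $\mathbb P(\mathcal A^c)\le\sqrt I|\xi|$ and the following property. For each $\alpha\in\mathbb R$ there is a Markov kernel, measurable in $\alpha$, which preserves the law of $X$ given $\mathcal A$ and moves $X$ to $X+t\xi$ for some $t\in\alpha+\mathbb Z$.*

We call this construction a *dial* in the direction $\xi$. The dial *works* on $\mathcal A$, and applying the kernel is *turning* it.

*Proof.* Let $\mathsf F$ be the density of $X$. The variables $(\mathsf f'/\mathsf f)(X_i)$ are independent and centred, so $\|\partial_\xi\mathsf F\|_1\le\sqrt I|\xi|$ by the Cauchy–Schwarz inequality. This proves the first claim.

Write $X=X^\perp+T\xi$ with $X^\perp\perp\xi$. Let $h$ be the density of $T$ given $X^\perp$, and put
$$\tilde h(t)=\sum_{i\in\mathbb Z}h(t+i),\qquad h_*=\min\tilde h .$$
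Given $X$, let $\mathcal A$ occur with probability $h_*/\tilde h(T)$. Then $\mathbb P(\mathcal A\mid X^\perp)=h_*$. Since $\tilde h$ has mean $1$ over a period, $h_*\geq1-\int|h'|$. The expectation of $\int|h'|$ is $\|\partial_\xi\mathsf F\|_1$, which gives the bound on $\mathbb P(\mathcal A^c)$.

Given $X^\perp$ and $\mathcal A$, the variable $T$ has density $h/\tilde h$, so it is uniform modulo $1$. The kernel keeps $X^\perp$ and replaces $T$ by $T+\alpha+i$ with probability $h(T+\alpha+i)/\tilde h(T+\alpha)$. It rotates $T$ modulo $1$ and then resamples $T$ given its residue, so it preserves the law. ∎

### 3.5 Multiscale Coupling

For a function $u$ on faces, let $(du)_e$ be its value on the left of $e$ minus its value on the right. Then $\operatorname{div}du=0$. We also allow functions on the faces of $\mathbb Z^2$ such that
$$u(y+Ke_1)=u(y),\qquad u(y+Ke_2)=u(y)+1.\tag{3.5}$$
For such a function, $du$ and $u$ modulo $1$ are well defined on the torus, and $\Phi(du)=1$.

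Our aim is to couple two copies of the current so that $J'=J+du$ with $u$ as in (3.5). We first shift by a slowly varying real function $u$. We then use dials to round $u$ to an integer on every face.

*Proof (Proposition 2.2.4).* Let $p_*=(p/9)^2$. Choose $A$ so that $20\sqrt I\le p_*$, and then $M$ so that $6A/\sqrt M\le p_*$.

**Step 1: real variables.** For $t\in\mathbb R$, let $\mathsf b(t)$ be the binomial probability of $\lfloor t\rfloor$, and let $\underline{\mathsf b}(t)=\inf_{|s|\le3A}\mathsf b(t+s)$. Then $\underline{\mathsf b}*\mathsf f*\mathsf f*\mathsf f\le\mathsf b$. The superlevel sets of $\mathsf b$ are intervals and $\max\mathsf b\le M^{-1/2}$, so $\int\underline{\mathsf b}\geq1-p_*$.

We may therefore generate the currents as follows, independently for each edge and independently of the set of closed edges. The edge $e$ is declared *smooth* with probability $\int\underline{\mathsf b}$, and *rough* otherwise. Draw a real number $S_e$ with density proportional to $\underline{\mathsf b}$ in the first case, and to $\mathsf b-\underline{\mathsf b}*\mathsf f*\mathsf f*\mathsf f$ in the second. Draw also three independent variables $G_e$, $G_{e,y}$, $G_{e,y'}$ with density $\mathsf f$, where $y,y'$ are the two faces along $e$.

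Call $e$ *usable* if it is open and smooth. On a usable edge set
$$J_e=\lfloor S_e+G_e+G_{e,y}+G_{e,y'}\rfloor .\tag{3.6}$$
On an open rough edge set $J_e=\lfloor S_e\rfloor$.

**Step 2: defects.** Give each face $y$ a dial in the direction $d\mathbf 1_y$, acting on its four variables $G_{e,y}$. A face is a *defect* if its dial does not work or if one of its sides is not usable. Let $D_0$ be the set of defects.

A defect has nine possible causes: its own dial, a closed side, or a rough side. One cause serves at most two faces. By (2.3) and independence, any $s$ given distinct causes, not involving edges issued from $\mathcal O$, occur together with probability at most $p_*^s$. Since $9\sqrt{p_*}=p$, every set $S$ of faces in the union of the networks satisfies
$$\mathbb P(S\subset D_0)\le\prod_{y\in S}w_0(y).\tag{3.7}$$

**Step 3: removing defects.** In each network we construct sets $D_0\supset D_1\supset\dots\supset D_{j_*}$ and maps $\Pi_j$ of $\mathbb R^2/K\mathbb Z^2$, starting from $\Pi_0=\mathrm{id}$.

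At stage $j<j_*$, call $x\in D_j$ *isolated* if no point of $D_j$ lies at a distance in $(a_j,a_{j+1}/3]$ from $x$. Choose by a fixed rule a maximal family of isolated points at mutual distances greater than $a_j$. These *centres* are then more than $a_{j+1}/3$ apart. The *island* of a centre $x$ is $D_j\cap B(x,a_j)$. Its *disc* is $B(x,d_j)$, where $d_j=3\cdot8^{j+3}a_j$. The disc contains no point of $D_j$ outside the island.

Let $\pi_j$ be the identity at distance more than $a_{j+1}/6$ from the centres. Around each centre it acts radially, sending the radii in $[0,2d_j]$ to $0$ and stretching $[2d_j,a_{j+1}/6]$ affinely onto $[0,a_{j+1}/6]$. This map moves points by at most $2d_j$, and its Lipschitz constant is at most $(1-36\cdot8^{-j-3})^{-1}$. Put $\Pi_{j+1}=\pi_j\circ\Pi_j$. Multiplying the Lipschitz constants and adding the displacements shows that
$$\Pi_j\text{ is 2-Lipschitz, moves points by at most }a_j,\text{ and is constant on each disc of an earlier stage.}\tag{3.8}$$
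The last property holds because $\Pi_i$ maps a disc $B(x,d_i)$ of stage $i$ into $B(x,2d_i)$, which $\pi_i$ collapses.

For a centre $x$ and each of the $j+3$ radii $t\in\{8a_j,8^2a_j,\dots,8^{j+3}a_j\}$, define
$$\phi_{x,t}(y)=\min\big\{1,\,(2-|\Pi_j(y)-x|/t)_+\big\}.$$
By (3.8), this function equals $1$ on the island and vanishes outside the disc. Its gradient is at most $2/t$ on every edge. It is supported on edges whose two faces lie at a distance between $t/2$ and $3t$ from $x$. There are at most $100t^2$ such edges, so $|d\phi_{x,t}|\le20$.

The gradient also vanishes inside every disc of an earlier stage. So the supports of these gradients are disjoint from each other and from all supports used before.

Attach to each $d\phi_{x,t}$ a dial acting on the variables $G_e$ of its support. Given the outcomes so far, these variables are still independent with density $\mathsf f$. If at least one dial of $x$ works, remove the island of $x$ from $D_j$. This defines $D_{j+1}$. Given the past, distinct centres fail independently, each with probability at most $p_*^{j+3}\le\frac12b_j^{-4}$.

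Call a network *clean* if its set $D_{j_*}$ is empty.

**Step 4: the probability of being clean.** We claim that
$$\mathbb P(S\subset D_j)\le\prod_{y\in S}w_j(y)\tag{3.9}$$
whenever the faces of $S$ that belong to a common network are more than $a_j$ apart. For $j=0$ this follows from (3.7).

Let $S$ be separated at scale $a_{j+1}$ and contained in $D_{j+1}$. Each $y\in S$ belongs to $D_j$, and one of two things happens. Either $y$ has a companion $y'\in D_j$ with $a_j<|y'-y|\le a_{j+1}/3$, or $y$ belongs to the island of a centre that fails. The failing centres are distinct, and $S$ together with the companions is separated at scale $a_j$. Summing over the alternatives and the companions, the induction hypothesis gives exactly the product of the expressions (2.2). This proves (3.9).

Since $\mathcal O$ is sparse, we deduce that for any $s$ given networks
$$\mathbb P(\text{none of them is clean})\le\Big(\sum_yw_{j_*}(y)\Big)^s\le2^{-s}.\tag{3.10}$$

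**Step 5: the coupling.** Let $\mathcal H$ record the closed edges, the smooth edges, the numbers $S_e$, and the outcomes of all dials. Given $\mathcal H$, the blocks of variables attached to different dials are independent, and each is conditioned only on its own outcome. The remaining *unused* variables $G_e$ are independent of these blocks and of each other, with density $\mathsf f$. In particular the networks are independent given $\mathcal H$.

Consider a clean network. Lift $\Pi_{j_*}$ to $\mathbb R^2$ and set
$$u_*(y)=\Pi_{j_*}(y)\cdot e_2/K .$$
This function satisfies (3.5). By (3.8), $|du_*|\le\sqrt8$ and $du_*$ is supported on unused edges.

We first check that $du_*$ and every $d\phi_{x,t}$ vanish on each edge that is not usable. The two faces of such an edge are adjacent defects. If one of them belongs to an island, so does the other, because the centre is isolated. Hence they are removed at the same stage $i$, from the same island. Functions of stages $j>i$, and $u_*$, are constant on the corresponding disc. At a stage $j\le i$, the two faces are either both in the island of $x$ or both outside its disc. In all cases the two values agree.

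We now build a second copy of the variables in three moves, keeping track of a function $u$.

1. By the first part of Lemma 3.4.1, couple the unused variables with a copy that equals $G+du_*$ with probability at least $\frac12$. If this fails, copy all other variables unchanged and stop. Otherwise set $u=u_*$.

2. For $j=j_*-1,\dots,0$, go through the centres $x$ whose island was removed at stage $j$. The current function $u$ is constant on the disc of $x$. Indeed, $u_*$ and the functions of later stages are constant there by (3.8), and those of the other centres of stage $j$ vanish there. Turn one working dial of $x$ by minus this constant. This adds a multiple of $\phi_{x,t}$ to $u$ and makes $u$ an integer on the island. No island treated before is affected, since the disc meets $D_j$ only in the island of $x$.

3. Now $u$ is an integer on $D_0$. For each remaining face $y$, turn its own dial by $-u(y)$. This adds a multiple of $\mathbf 1_y$ to $u$ and makes $u(y)$ an integer.

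Variables not mentioned are copied unchanged. Each dial is turned at most once, by an amount determined by $\mathcal H$ and the preceding moves, which do not involve its block. Since each kernel preserves the conditional law of its block, the second copy has the same law given $\mathcal H$ as the first.

If the first move succeeds, the final function $u$ is integer valued and satisfies (3.5). The sum in (3.6) has increased by $(du)_e$ on each usable edge, and $du$ vanishes on the other edges. The two currents $J$ and $J'$ therefore satisfy, with conditional probability at least $\frac12$,
$$\operatorname{div}J'=\operatorname{div}J,\qquad\Phi(J')=\Phi(J)+1 .\tag{3.11}$$

**Step 6: conclusion.** In one network, put
$$\psi=e^{\mathrm i\theta\Phi(J)},\qquad\varphi=\mathbb E[\psi\mid\mathcal H,\operatorname{div}J],\qquad\kappa^{\mathcal H}=\mathbb E\big[|\varphi|^2\mid\mathcal H\big].$$
Define $\psi'$ and $\varphi'$ by the same functions of $J'$. On the event (3.11) we have $\varphi'=\varphi$ and $|\psi-\psi'|^2=4\sin^2(\theta/2)$. So a clean network satisfies
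$$2(1-\kappa^{\mathcal H})=\mathbb E\big[|\psi-\varphi|^2+|\psi'-\varphi'|^2\mid\mathcal H\big]\geq\sin^2(\theta/2).$$

The number $\mathbb E[\kappa_1\cdots\kappa_q]$ is the mean square of the conditional expectation of $\psi_1\cdots\psi_q$, given the closed edges and all the divergences. Conditioning also on $\mathcal H$ can only increase it. With $\zeta=\frac12\sin^2(\theta/2)$, we obtain
$$\mathbb E[\kappa_1\cdots\kappa_q]\le\mathbb E\prod_{i=1}^q\kappa_i^{\mathcal H}\le\mathbb E\prod_{i=1}^q\big(1-\zeta+\zeta\,\mathbf 1_{i\text{ is not clean}}\big)\le(1-\zeta/2)^q .$$
The last inequality follows by expanding the product and using (3.10). ∎

### 3.6 Superfluidity

*Proof (Theorem 1.3.1).* By Lemma 2.2.3 and the Borel–Cantelli lemma, almost surely the set of holes is sparse for all large integers $L$. This set depends neither on $\lambda$ nor on $\beta$. For such $L$, formula (1.1) and Propositions 2.3.2 and 2.2.4 give
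$$e^{-2\beta(\Omega(\theta)-\Omega(0))}\le\big(1-\tfrac14\sin^2(\theta/2)\big)^{nm}.$$
Since $\beta=n\tau$ and $\sin^2(\theta/2)\geq\theta^2/\pi^2$ for $|\theta|\le\pi$,
$$\Omega(\theta)-\Omega(0)\geq\frac m{8\tau}\sin^2(\theta/2)\geq\frac{c\,\theta^2}\lambda .$$
Lemma 3.1.2 gives $\rho\le C/\lambda$, which proves the lower bound.

The operator $H$ is real, so the total momentum has zero mean in its Gibbs state. The Peierls–Bogoliubov inequality then gives
$$\Omega(\theta)-\Omega(0)\le\langle H_\theta-H\rangle=\rho\theta^2/2 .$$
Comparing the last two displays also gives $\rho\geq c/\lambda$. ∎

*Proof (Proposition 1.3.3).* 1. This is Hohenberg's argument [Hoh67], combined with our density bounds. Let $h\in L^2(Q_z)$ and $h'\in L^2(Q_{z'})$ be unit vectors in cells at a large distance $t$. Choose a logarithmic cutoff $\chi$, equal to $1$ on $Q_z$ and $0$ on $Q_{z'}$, with $\sum_{z''}\sup_{Q_{z''}}|\nabla\chi|^2\le C/\log t$.

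Put $B=a^*(h)a(h')$ and $\Gamma=d\Gamma(\chi)$. Then $[\Gamma,B]=B$ and $[\Gamma,[H,\Gamma]]=d\Gamma(|\nabla\chi|^2)$. Bogoliubov's inequality (see [DLS78]) and Lemma 3.1.2 give
$$|\langle[\Gamma,B]\rangle|^2\le\frac\beta2\,\langle BB^*+B^*B\rangle\,\langle[\Gamma,[H,\Gamma]]\rangle\le\frac{C\beta}{\lambda^3\log t}.$$
So the block of the density matrix between two cells has a norm that tends to zero with their distance. All blocks have norm at most $C/\lambda$. The Schur test concludes.

2. For $\mu<0$, the loop representation [Gin70] describes the gas as a Gibbs modification of a Poisson process of loops with the finite intensity
$$\sum_{j\geq1}\frac{e^{\beta\mu j}}j\int\mathbb W^{(\beta j)}_{x,x}\,dx,$$
where the superscript is the duration. Adding a loop increases the energy, because $v,V\geq0$. By the Mecke formula, the probability that some loop is not contractible is at most
$$L^2\sum_{j\geq1}\frac{e^{\beta\mu j}}{2\pi\beta j^2}\sum_{w\in\mathbb Z^2\setminus\{0\}}e^{-|w|^2L^2/(2\beta j)}.$$
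This is exponentially small in $L$, since $\beta|\mu|j/2+|w|^2L^2/(2\beta j)\geq\sqrt{|\mu|}\,|w|L$. Hence so is $\mathbb P(W\neq0)$, and (1.1) concludes. ∎

## A Notation Table

| Symbol | Meaning | Section |
|---|---|---|
| $a_j,\ b_j,\ j_*$ | Scales, their ratios, and the last stage | 2.2 |
| $D_j$ | Defects remaining at stage $j$ | 3.5 |
| $\gamma_k,\ n,\ \tau$ | Layers, their number and their duration | 2.1 |
| $J,\ \Phi(J),\ \kappa$ | Current, flux and predictability of a network | 2.2 |
| $K,\ \ell,\ Q_z$ | Number of cells per side, their size, and the cells | 2.3 |
| $M,\ m$ | Size of a packet, and number of packets per edge | 3.3 |
| $\Pi_j$ | Map collapsing the discs of earlier stages | 3.5 |
| $T_F,\ \mathbb P_F,\ \Psi(F)$ | Tilted transfer operator, measure and pressure | 2.1 |
| $U,\ \hat U$ | Pair energy of two bridges and its majorant | 2.1, 3.3 |
| $w_j$ | Weights defining sparseness | 2.2 |
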